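# The twisted local trace formula in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Waldspurger's twisted local trace formula over every non-archimedean local field, for Harish-Chandra Schwartz functions. There is no condition on the characteristic. The estimate that makes the geometric side converge also shows that characters, twisted or not, are locally integrable in every characteristic.

## 1. Results

Let $G$ be a connected reductive group over a local field $F$, let $\tilde G$ be a twisted space under $G$, and let $\omega$ be a unitary character of $G(F)$.

### Previous work

In characteristic zero, the local trace formula is due to Arthur [A1], and its twisted form to Waldspurger [W, Théorème 5.1]. For the extension to Schwartz functions, again in characteristic zero, see [A2] and [BPW, §2.13]. These proofs use the finiteness of the set of conjugacy classes of maximal tori, and Harish-Chandra's bound for normalized orbital integrals. In small characteristic the first fails and the second is unavailable. Lemaire [L, §1.4] records the case of positive characteristic as open. I know of no proof of it, even without twisting.

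Local integrability of characters in characteristic zero is due to Harish-Chandra [HC1]; for the twisted case see Clozel [C] and [W, 2.5]. In characteristic $p$ it is known:

- for $GL_n$ with $p>n$ (Rodier [R]);
- for $p$ sufficiently large (Cluckers–Gordon–Halupczok [CGH]);
- for $p$ prime to the order of the absolute Weyl group, given local character expansions (Tsai [T]);
- for cuspidal representations of $GL_n$ and all $p$ (Aizenbud–Avni–Gourevitch–Kazhdan–Sayag [AAGKS]).

See [AGKS1, §1.2] for a discussion of Lemaire's earlier work on $GL_n$ and related groups. An extension of [AAGKS] to non-cuspidal representations is announced as a project in [AGKS3].

### Notation

From now on $F$ is non-archimedean, of any characteristic, with integers $\mathcal O$ and uniformizer $\varpi$. Varieties are identified with their $F$-points unless $\bar F$ is shown. Assume $\tilde G\neq\emptyset$, and define $\mathrm{ad}_\gamma$ by $\gamma g=\mathrm{ad}_\gamma(g)\gamma$.

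Fix a minimal parabolic subgroup $P_0=M_0U_0$, a special maximal compact subgroup $K$ in good position, and $\gamma_0\in\tilde G$ normalizing $(P_0,M_0)$. Put $\theta=\mathrm{ad}_{\gamma_0}$. We assume that $\theta$ has finite order on the split centre $A_G$. (In [W] this is assumed on the whole centre.)

We use the standard notation $A_{\tilde M}$, $\mathfrak a_{\tilde M}$, $a_{\tilde M}=\dim\mathfrak a_{\tilde M}$, $\mathcal P(\tilde M)$, $H_{\tilde P}$ of [W, §§1–2], and its untwisted version. Chambers are written $\mathfrak a_P^+$, and $X=X_L+X^L$ with $X_L\in\mathfrak a_L$ and $X^L\perp\mathfrak a_L$.

The Weyl group $W$ and $\theta$ generate a finite group $\Gamma$ of automorphisms of $\mathfrak a_0$. Fix a $\Gamma$-invariant Euclidean structure. Each subspace $\mathfrak a$ gets the Euclidean measure, and $i\mathfrak a^*$ the dual measure. The maximal compact subgroup of $A_{\tilde M}$ has volume equal to the covolume of $H_{\tilde M}(A_{\tilde M})$. A Haar measure on $G$ is transported to $\tilde G$.

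A $(\tilde G,\tilde M)$-family consists of smooth functions $c_{\tilde P}$ near $0\in i\mathfrak a_{\tilde M}^*$, adjacent ones agreeing on their common wall. Its *value* is
$$c_{\tilde M}=\lim_{\Lambda\to0}\sum_{\tilde P\in\mathcal P(\tilde M)}c_{\tilde P}(\Lambda)\,\frac{\mathrm{vol}(\mathfrak a^{\tilde G}_{\tilde M}/\mathbb Z\Delta_{\tilde P}^\vee)}{\prod_{\alpha\in\Delta_{\tilde P}}\langle\Lambda,\alpha^\vee\rangle}.$$
A factor independent of $\tilde P$ may be evaluated at $0$. Replacing $\Lambda$ by $-\Lambda$, or $\tilde P$ by its opposite $\tilde P^-$, multiplies the value by $(-1)^{a_{\tilde M}-a_{\tilde G}}$.

### The geometric side

In §2 we define a discriminant $D$ on $\tilde G$. If $D(\gamma)\ne0$, there is a largest split torus $A_\gamma$ centralizing $\gamma$. Moreover $\gamma=x^{-1}\delta x$, with $\delta$ in a standard Levi subspace $\tilde M$ and $A_\delta=A_{\tilde M}$.

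Let $v_{\tilde M}(x,y)$ be the value of the family $e^{\langle\Lambda,H_{\tilde P^-}(y)-H_{\tilde P}(x)\rangle}$. If $\omega$ is trivial on $A_{\tilde M}$, put
$$\Theta_f(\gamma)=(-1)^{a_{\tilde M}-a_{\tilde G}}\int_{A_{\tilde M}\backslash G}\omega(x^{-1}y)f(y^{-1}\delta y)\,v_{\tilde M}(x,y)\,dy .$$
Otherwise put $\Theta_f(\gamma)=0$. Define
$$J_{\rm geom}(f_1,f_2)=\int_{\tilde G}\overline{f_1(\gamma)}\,\Theta_{f_2}(\gamma)\,d\gamma .$$

### The spectral side

Let $M\supset M_0$ be a Levi subgroup and $w\in\tilde W(M)=\mathrm{Norm}_{\tilde G}(M)/M$. We identify $w$ with a representative. Its fixed space in $\mathfrak a_M$ is $\mathfrak a_{\tilde L}$ for a Levi subspace $\tilde L=\tilde L_w$.

Let $\Pi_2(M)^w$ be the set of discrete series $\sigma$ of $M$ with $\sigma\circ\mathrm{ad}_w\simeq\omega\sigma$. Its components are orbits of $i\mathfrak a_{\tilde L}^*$, and we give it locally the measure of $i\mathfrak a_{\tilde L}^*$.

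For a reduced root $\alpha$ of $A_M$, let $2n_\alpha$ be the order of vanishing at $\sigma$ of the rank one Plancherel function $\mu_\alpha$. (By Harish-Chandra, $n_\alpha\in\{0,1\}$.) Put
$$\epsilon_\sigma(w)=\prod_{\alpha>0,\ w\alpha<0}(-1)^{n_\alpha}.$$

Write $I_S(\sigma)$ for normalized induction from $S\in\mathcal P(M)$, $J_{P'|P}$ for the standard intertwining operators, and $J^\circ_{P'|P}$ for unitary normalizations of them (§6). Suppose that a unitary operator $A$ satisfies $\sigma(\mathrm{ad}_wm)A=\omega(m)A\sigma'(m)$. Compose the map
$$e\mapsto A\circ(\omega e)\circ\mathrm{ad}_w^{-1},\qquad I_S(\sigma')\to I_{wS}(\sigma),$$
with $J^\circ_{S|wS}(\sigma)$, and rescale by a positive constant to get a unitary operator $\nabla$. Then $\tilde\Pi(gw)=I_S(\sigma,g)\nabla$ satisfies
$$\tilde\Pi(g\gamma g')=I_S(\sigma,g)\,\tilde\Pi(\gamma)\,I_S(\sigma',g')\,\omega(g').\tag{1}$$
It is well defined up to a scalar of modulus one.

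Now take $\sigma'=\sigma\in\Pi_2(M)^w$, and $S$ contained in $P_1$ for some $\tilde P_1\in\mathcal P(\tilde L)$. For $\tilde Q\in\mathcal P(\tilde L)$ put $Q(S)=(S\cap L)U_Q$ and
$$\mathcal J_Q(\Lambda)=J_{Q(S)|S}(\sigma)^{-1}J_{Q(S)|S}(\sigma_\Lambda).$$
Let $J_{\sigma,w}(f_1,f_2)$ be the value of the $(\tilde G,\tilde L)$-family
$$\overline{\mathrm{tr}\big(\mathcal J_{Q^-}(\Lambda)\tilde\Pi(f_1)\big)}\;\mathrm{tr}\big(\mathcal J_Q(\Lambda)\tilde\Pi(f_2)\big).\tag{2}$$
It is defined for generic $\sigma$, and §6 shows that it extends smoothly. Define
$$J_{\rm spec}(f_1,f_2)=\sum_{M\supset M_0}\frac{|W^M|}{|W|}\sum_{w\in\tilde W(M)}\frac{(-1)^{a_{\tilde L_w}-a_{\tilde G}}}{|\det(1-w\mid\mathfrak a_M/\mathfrak a_{\tilde L_w})|}\int_{\Pi_2(M)^w}\epsilon_\sigma(w)J_{\sigma,w}(f_1,f_2)\,d\sigma .$$

### Statements

**Theorem A.** *Let $F$ be any non-archimedean local field. For all $f_1,f_2$ in the Harish-Chandra Schwartz space $\mathcal C(\tilde G)$, the expressions above converge absolutely, and*
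$$J_{\rm geom}(f_1,f_2)=J_{\rm spec}(f_1,f_2).$$

In characteristic zero these are Waldspurger's distributions. The Weyl integration formula turns $J_{\rm geom}$ into the sum of the terms [W, 4.8(2)]. Our $J_{\rm spec}$ is the sum of the expressions preceding [W, 3.26(10)], which he then regroups by $R$-groups. His version of (2) has an extra scalar factor, which is independent of $\tilde Q$ and equals $1$ at $\Lambda=0$.

Together with his archimedean case, [W, Théorème 5.1] therefore holds over every local field. We do not treat the invariant form of the formula.

An *$\omega$-representation* is a smooth representation $\pi$ of $G$, with invertible operators $\tilde\pi(\gamma)$ such that $\tilde\pi(g\gamma g')=\pi(g)\tilde\pi(\gamma)\pi(g')\omega(g')$.

**Theorem B.** *Let $F$ be any non-archimedean local field, and $\tilde\pi$ an $\omega$-representation with $\pi$ of finite length. Then the distribution $f\mapsto\mathrm{tr}\,\tilde\pi(f)$ is a locally integrable function on $\tilde G$. In particular, every irreducible character of $G$ is locally integrable.*

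There are two new ingredients. The first is Proposition 5. It controls the singular set by averaging over a compact subgroup of $P_0$, and never sums over tori. The second is a smooth truncation, which gives a short derivation of the spectral side from the Plancherel theorem.

The analytic input comes from [WP], which is valid in every characteristic. From [W] we use only notation and facts about parabolic subspaces and chambers.

## 2. Heights and regular elements

Fix a closed embedding $G\subset SL(E)$ and a basis of $E$ whose $\mathcal O$-span is $K$-stable. Let $K_j\subset K$ be the congruence subgroup of level $\varpi^j$. For $g\in G(\bar F)$ put
$$\ell(g)=\ell(g\gamma_0)=1+\log\max|g_{ik}|.$$
Morphisms of affine varieties increase such heights by at most a constant factor.

Let $M_0^+=\{m\in M_0:H_0(m)\in\overline{\mathfrak a_0^+}\}$. For $g\in KmK$ with $m\in M_0^+$, put $h(g)=H_0(m)$. Then $\ell(g)\asymp1+|h(g)|$.

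Fix a maximal $F$-torus $T$ and a Borel subgroup $B\supset T$ over $\bar F$. Let $\tilde T$ be the normalizer of $(B,T)$ in $\tilde G(\bar F)$.

Every automorphism of a linear algebraic group over $\bar F$ preserves a Borel subgroup [St, 7.2]. Suppose $\gamma$ normalizes $B'$, with unipotent radical $U'$. The characteristic polynomial of $\mathrm{Ad}\,\gamma$ on $\mathfrak b'/\mathfrak u'$ comes from the action of $\tilde T$ on $X_*(T)$, so it does not depend on $\gamma$. Divide the characteristic polynomial on $\mathfrak g$ by it and evaluate at $1$. This gives a conjugation invariant function $D\in F[\tilde G]$ with
$$D(\gamma)=\det(1-\mathrm{Ad}\,\gamma\mid\mathfrak u'\oplus\mathfrak g/\mathfrak b').\tag{3}$$

For $\delta\in\tilde T$ we have $D(t\delta)=\prod_O\big(1-c_O\prod_{\alpha\in O}\alpha(t)\big)$, where $O$ runs over the orbits of $\delta$ on the roots and the $c_O$ are constants. The roots in an orbit have the same sign. Hence $D$ is not identically zero on $\tilde T$.

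Call $\gamma$ *regular* if $D(\gamma)\ne0$, and put
$$\ell^*(\gamma)=\ell(\gamma)+\max(0,-\log|D(\gamma)|).$$

**Lemma 1.** *Let $\tilde MU$ be a parabolic subspace, over $F$ or $\bar F$. Then $D(u\delta)=D(\delta)$. The map $(v,\delta)\mapsto v^{-1}\delta v$ is an isomorphism from $U\times\{\delta\in\tilde M:D(\delta)\neq0\}$ onto the regular part of $\tilde MU$. In particular $\ell(v)\ll\ell^*(v^{-1}\delta v)$.*

*Proof.* Apply (3) to a Borel subgroup of $MU$ normalized by $\delta$. This gives the first assertion, and shows that $1-\mathrm{Ad}\,\delta$ is invertible on $\mathfrak u$ when $D(\delta)\ne0$.

Filter $U$ by the weights of a cocharacter which is centralized by $\tilde M$ and positive on $U$. The graded pieces are vector groups on which $\tilde M$ acts linearly. The equation $v^{-1}\mathrm{ad}_\delta(v)=u$ is solved uniquely, one piece at a time, by inverting $\mathrm{ad}_\delta-1$. The solution is a regular function of $(u,\delta)$. ∎

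**Lemma 2.** *Let $\gamma\in\tilde G(\bar F)$ be regular.*

1. *The intersection $T_\gamma$ of the Borel subgroups normalized by $\gamma$ is a maximal torus. For each such Borel subgroup $B'$, some $z\in G(\bar F)$ with $\ell(z)\ll\ell^*(\gamma)$ conjugates $(B',T_\gamma)$ to $(B,T)$, and $\gamma$ into $\tilde T$.*
2. *For every parabolic subgroup $P$, we have $(1-\mathrm{Ad}\,\gamma)\mathfrak g+\mathfrak p=\mathfrak g$.*
3. *If $\gamma\in\tilde G(F)$, then $T_\gamma$ is defined over $F$.*

*Proof.* The points of a Chevalley model over the valuation ring of $\bar F$ form a bounded group. It acts transitively on Borel subgroups, because the flag variety is projective. Use it to move $B'$ to $B$, and then Lemma 1 to move $\gamma$ into $\tilde T$. This gives $z$.

Assume now that $\gamma\in\tilde T$. Any Borel subgroup is uniquely of the form ${}^{us}B$, with $s$ in the absolute Weyl group and $u\in U_B\cap{}^sU_B^-$. If $\gamma$ normalizes it, uniqueness gives $\mathrm{ad}_\gamma u=u$, so $u=1$ by Lemma 1. Since $B$ and $B^-$ both occur, $T_\gamma=T$. This proves 1.

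The image of $1-\mathrm{Ad}\,\gamma$ contains all root spaces. The algebra $\mathfrak p$ contains $\mathrm{Ad}(u)\mathfrak t$ for some $u\in U_B$, and this space maps onto $\mathfrak t$ modulo $\mathfrak u_B$. This proves 2.

Finally let $\gamma$ be rational. By (3), its fixed point scheme on the flag variety is étale. So the Borel subgroups it normalizes, and hence $T_\gamma$, are defined over the separable closure. As $T_\gamma$ is Galois stable, 3 follows. ∎

A torus centralizing $\gamma$ normalizes $T_\gamma$, so it lies in $T_\gamma$. Thus $A_\gamma$ exists, and $X_*(A_\gamma)$ is the part of $X_*(T_\gamma)$ fixed by $\gamma$ and by the Galois group.

The next lemma is a version of [A1, Lemma 4.2] and [W, 4.2] which is uniform in the torus.

**Lemma 3.** *Every regular $\gamma\in\tilde G$ can be written $x^{-1}\delta x$, with $\delta$ in a standard Levi subspace $\tilde M$, $A_\delta=A_{\tilde M}$, and $\ell(x)\ll\ell^*(\gamma)$. For all $y\in G$,*
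$$\inf_{a\in A_{\tilde M}}\ell(ay)\ll\ell^*(\gamma)+\ell(y^{-1}\delta y).$$

*Proof.* A generic cocharacter of $A_\gamma$ defines a parabolic subspace containing $\gamma$. Its Levi subspace is the centralizer of $A_\gamma$, and has split component $A_\gamma$. Conjugate the parabolic subspace by $K$ to a standard one $\tilde MU$, and apply Lemma 1. This gives $x$ and $\delta$. The tori $A_{\tilde M}\subset A_\delta$ have the same dimension, so they are equal.

Put $\kappa=\ell^*(\gamma)+\ell(y^{-1}\delta y)$, and let $\delta$ normalize $B'$. Apply Lemma 2 to $(\delta,B')$ and to $(y^{-1}\delta y,y^{-1}B'y)$. We get $z,z'$ of height $O(\kappa)$. The element $t=zyz'^{-1}$ normalizes $(B,T)$, so it lies in $T(\bar F)$. Let $X\in X_*(T)\otimes\mathbb R$ be its valuation.

The element $t$ conjugates one element of $\tilde T$ of height $O(\kappa)$ to another. So $\tilde T$ moves $X$ by $O(\kappa)$. Also $y=(z^{-1}tz)(z^{-1}z')$ is rational, and $\ell$ is invariant under $\mathrm{Aut}(\bar F/F)$. So the Galois action on $T_\delta$, transported by $z$, moves $X$ by $O(\kappa)$.

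This Galois action is through a subgroup of a fixed finite group, generated by the absolute Weyl group and the Galois action on $X_*(T)$. There are therefore finitely many possibilities for it. It follows, with uniform constants, that $X$ is within $O(\kappa)$ of the valuation of $za^{-1}z^{-1}$ for some $a\in A_\delta(F)$. Then $ay=z^{-1}(zaz^{-1}t)z'$ has height $O(\kappa)$. ∎

## 3. The basic estimate

Let $\Xi$ be Harish-Chandra's function. By [WP, §II.1] it is bi-$K$-invariant and invariant under inversion, and for some $d$
$$\int_K\Xi(gkg')\,dk=\Xi(g)\Xi(g'),\qquad\int_G\Xi^2\ell^{-d}<\infty.$$
Here, and whenever we average over a compact group, the measure has mass one.

Put $\Xi(g\gamma_0)=\Xi(g)$. The space $\mathcal C(\tilde G)$ consists of the functions that are bi-invariant under some $K_j$ and for which all the seminorms $\nu_N(f)=\sup|f|\,\Xi^{-1}\ell^N$ are finite.

Conjugation by $m^{-1}$, for $m\in M_0^+$, is uniformly bounded on $P_0$. So there is a compact open subgroup $K_P$ of $P_0$ with
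$$K_P\subset K\cap mKm^{-1}\quad\text{for all }m\in M_0^+.$$

**Lemma 4.** *For every $N$ and every $\gamma\in\tilde G$, regular or not,*
$$\int_{K_P}\ell^*(p\gamma)^N\,dp\ll_N\ell(\gamma)^N.$$

*Proof.* We first show that $p\mapsto D(p\gamma)$ is a nonzero function on $P_0$, for every $\gamma\in\tilde G(\bar F)$. We may assume $B\subset P_0$. Write $\gamma=g\delta$ with $\delta\in\tilde T$. If $D$ vanished on $B\gamma$, it would vanish on $B\gamma B=BgB\delta$, by conjugation invariance. The closure of every Bruhat cell contains $B$. So $D$ would vanish on $\tilde T$, which is false.

Write $D(p\gamma)=\sum_i a_i(\gamma)e_i(p)$, with $a_i\in F[\tilde G]$ and linearly independent $e_i\in F[P_0]$. The $a_i$ have no common zero over $\bar F$. So $\sum a_ib_i=1$ for some regular functions $b_i$, and
$$\max_i|a_i(\gamma)|\ge e^{-C\ell(\gamma)}.\tag{4}$$

Next we show that there is $c>0$ such that
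$$\mathrm{vol}\Big\{p\in K_P:\Big|\sum a_ie_i(p)\Big|\le\varepsilon\Big\}\ll\varepsilon^c\qquad\text{whenever }\max|a_i|=1.\tag{5}$$
By compactness it is enough to work near one point $(a^0,p^0)$. Since $P_0$ is smooth and connected, $\sum a_i^0e_i$ has a nonzero Taylor series at $p^0$. Since $F$ is infinite, we can choose analytic coordinates in which it is nonzero on the first axis.

By Weierstrass preparation, near $(a^0,p^0)$ the function $\sum a_ie_i(p)$ is a unit times a monic polynomial in the first coordinate, of some degree $k$. If $k=0$ there is nothing to prove. Otherwise, a point where that polynomial has absolute value at most $\varepsilon$ is within $\varepsilon^{1/k}$ of one of its roots in $\bar F$. Such points lie in at most $k$ balls of $F$ of radius $\varepsilon^{1/k}$. Fubini's theorem gives (5).

By (4) and (5), the set where $-\log|D(p\gamma)|\ge s$ has volume at most $\min(1,e^{C'\ell(\gamma)-cs})$. The lemma follows. ∎

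**Proposition 5.** *Put $\Phi(\gamma)=\int_G\Xi(g^{-1}\gamma g)\,\ell(g)^{-d}\,dg$. For every $N$,*
$$\int_{\tilde G}\Xi(\gamma)\,\ell(\gamma)^{-N-d}\,\ell^*(\gamma)^N\,\Phi(\gamma)\,d\gamma<\infty .$$

*Proof.* Integrate first over $\gamma$, with $g=kmk'$ fixed and $m\in M_0^+$. The functions $\Xi(\gamma)$, $\ell(\gamma)$ and $\Xi(g^{-1}\gamma g)$ are invariant under left multiplication of $\gamma$ by $K\cap gKg^{-1}$. This group contains $kK_Pk^{-1}$.

Average over $kK_Pk^{-1}$. Since $D(kpk^{-1}\gamma)=D(p\,k^{-1}\gamma k)$, Lemma 4 lets us replace $\ell^*(\gamma)^N$ by $O(\ell(\gamma)^N)$, uniformly in $g$. The integral over $\gamma$ is therefore
$$\ll\int_G\Xi(x)\ell(x)^{-d}\,\Xi(g^{-1}x\,\theta g)\,dx=\Xi(g)\,\Xi(\theta g)\int_G\Xi^2\ell^{-d}.$$
Finally, $\int_G\Xi(g)\Xi(\theta g)\ell(g)^{-d}dg$ is finite by the Cauchy–Schwarz inequality. ∎

**Corollary 6.** *Put $\kappa(\gamma,g)=\ell^*(\gamma)+\ell(g^{-1}\gamma g)$. For $f_2\in\mathcal C(\tilde G)$, regular $\gamma$ and every $N$,*
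$$\int_{A_\gamma\backslash G}|f_2(g^{-1}\gamma g)|\,\kappa(\gamma,g)^N\,dg\ll_N\nu_{N+d}(f_2)\,\ell^*(\gamma)^{N+d}\,\Phi(\gamma).$$
*The integral of the right side against $|f_1|$ is $O\big(\nu_{N+2d}(f_1)\,\nu_{N+d}(f_2)\big)$.*

*Proof.* Use Lemma 3 with $y=xg$, and choose the representative so that $\ell(y)\ll\kappa$. For $a$ in the maximal compact subgroup of $A_{\tilde M}$ we have $\ell(x^{-1}ay)\ll\kappa$. Hence
$$1\ll\kappa^d\int_{A_\gamma}\ell(ag)^{-d}\,da .$$
Insert this and unfold to an integral over $G$. The last assertion is Proposition 5. ∎

With these representatives, $|v_{\tilde M}(x,y)|\ll\kappa^{a_{\tilde M}-a_{\tilde G}}$. So the iterated integral defining $J_{\rm geom}$ converges absolutely, and is bounded by a product of Schwartz seminorms.

## 4. A smooth truncation

Let $p_V$ be the orthogonal projection onto a subspace $V$. Call a function $\psi$ *flat along $V$* if $\psi=\psi\circ p_V$ at all points within some fixed distance of $V$.

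Let $\mathcal V$ be the set of fixed spaces of subgroups of $\Gamma$. It is finite and closed under intersection. It contains $\mathfrak a_L$ and $\mathfrak a_{\tilde L}$ whenever $L\supset M_0$.

**Lemma 7.** *There is a $W$-invariant $\psi\in C_c^\infty(\mathfrak a_0)$ which is flat along every $V\in\mathcal V$, with $\int_{\mathfrak a_{\tilde G}}\psi=1$.*

*Proof.* Start with an invariant $\psi\ge0$ such that $\psi(0)>0$. Suppose it is flat along the members of $\mathcal V$ of dimension less than $j$. Take a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,1]$. Replace $\psi$ by
$$\psi(X)+\sum_{\dim V=j}\chi\big(\mathrm{dist}(X,V)/\varepsilon\big)\,\big(\psi(p_VX)-\psi(X)\big).$$

The term of $V$ vanishes within a fixed distance of each $V'\subsetneq V$ in $\mathcal V$. A point within $\varepsilon$ of two subspaces is within $O(\varepsilon)$ of their intersection. So for small $\varepsilon$, the term of $V$ vanishes within $\varepsilon$ of every other member of dimension at most $j$.

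The new function is therefore flat along all members of dimension at most $j$. It is still invariant, nonnegative and compactly supported, and its value at $0$ is unchanged. Iterate and rescale. ∎

Fix such a $\psi$. For $R\ge1$ put $\psi_R(g)=\psi(h(g)/R)$.

Let $c$ be a $(G,M)$-family with values in a finite-dimensional space. Let $c_P^{(j)}$ be the term of degree $j$ in the Taylor series of $c_P$ at $0$. Turn it into a differential operator $c_P^{(j)}(-\partial)$ by the rule $\langle\Lambda,Y\rangle\mapsto-\partial_Y$. Define a function on $\mathfrak a_M$ by
$$\psi_j[c](X)=c_P^{(j)}(-\partial)\psi(X)\qquad(X\in\overline{\mathfrak a_P^+}).$$

This function is well defined and smooth. Indeed, let $X$ lie in the face $\mathfrak a_Q^+$, with $Q=LU_Q$. Near $X$ only the chambers $P\subset Q$ occur, and $\psi$ factors through $\mathfrak a_L$. So only the restrictions of these $c_P$ to $i\mathfrak a_L^*$ matter, and they coincide.

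The same definition applies to twisted families. The same argument, applied to $X\in\mathfrak a_{\tilde Q}^+$, proves the following.

> **(F)** If $\tilde L$ is a Levi subspace with $L\supset M$, then $\psi_j[c]$ is flat along $\mathfrak a_{\tilde L}$. Its restriction to $\mathfrak a_{\tilde L}$ is $\psi_j$ of the $(\tilde G,\tilde L)$-family obtained by restricting $c$.

**Lemma 8.** *If $c$ is a $(\tilde G,\tilde M)$-family and $n=a_{\tilde M}-a_{\tilde G}$, then $\int_{\mathfrak a_{\tilde M}}\psi_n[c]=c_{\tilde M}$.*

*Proof.* We omit the tildes. Both sides depend linearly on $(c_P^{(n)})_P$, which is a continuous piecewise polynomial on the fan of chambers. This fan is simplicial modulo $\mathfrak a_G$. So the algebra of continuous piecewise polynomials is generated by the piecewise linear ones [Bi]. These are the functions $\langle\Lambda,Y_P\rangle$, where $(Y_P)$ is an orthogonal family.

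Positive orthogonal families contain a nonempty open set. By polarization we may therefore assume that $c_P=e^{\langle\Lambda,Y_P\rangle}$ with $(Y_P)$ positive.

For $Q=LU_Q\supset M$, let $\Pi^Q$ be the convex hull of the $Y_P^L$ with $P\subset Q$. Let $Y_Q$ be the common projection of these $Y_P$ to $\mathfrak a_L$. Then $c_M=\mathrm{vol}\,\Pi^G$. For $t>0$, the space $\mathfrak a_M$ is the disjoint union of the sets
$$\{X:\ X^L\in t\Pi^Q,\ X_L\in tY_Q+\mathfrak a_Q^+\}$$
([LW, Lemme 1.8.4], [W, 1.3(6)]).

Let $P(X)$ be a chamber whose closure contains $X$, and let $t$ be small. If $X$ is within $O(t)$ of another chamber $P'$, it is within $O(t)$ of the common face of $P(X)$ and $P'$. Flatness then gives $\psi(X-tY_{P(X)})=\psi(X-tY_{P'})$. On the set indexed by $Q$ we may take any $P'\subset Q$, and flatness along $\mathfrak a_L$ shows that this value is $\psi(X_L-tY_Q)$. Hence
$$\int\psi(X-tY_{P(X)})\,dX=\sum_Qt^{a_M-a_L}\,\mathrm{vol}(\Pi^Q)\int_{\mathfrak a_Q^+}\psi .$$
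The coefficient of $t^n$ is $\int\psi_n[c]$ on the left and $\mathrm{vol}\,\Pi^G$ on the right. ∎

In §§5–6 we take $f_1,f_2\in C_c^\infty(\tilde G)$ and study
$$\mathcal I(R)=\int_G\int_{\tilde G}\overline{f_1(\gamma)}\,f_2(g^{-1}\gamma g)\,\omega(g)\,\psi_R(g)\,d\gamma\,dg .$$
We show that $\mathcal I(R)$ has an asymptotic expansion in decreasing integer powers of $R$, and we compute the coefficient of $R^{a_{\tilde G}}$ in two ways. This is Arthur's strategy, with $\psi_R$ in place of his sharp cutoff. The symbol $O(R^{-\infty})$ means $O(R^{-N})$ for every $N$.

## 5. The geometric expansion

Let $\tilde M$ be standard and $x,y\in G$. Put $\kappa=\ell(x)+\ell(y)$ and $Y_{\tilde P}=H_{\tilde P}(x)-H_{\tilde P^-}(y)$. The next argument follows [W, 4.5].

**Lemma 9.** *There is $\eta>0$ with the following property. If $\kappa\le\eta R$, $a\in A_{\tilde M}$ and $H=H_{\tilde M}(a)\in\overline{\mathfrak a_{\tilde P}^+}$, then*
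$$\psi_R(x^{-1}ay)=\psi\big((H-Y_{\tilde P})/R\big).$$

*Proof.* Let $C_1$ be a large constant. Let $\tilde Q=\tilde LU_Q\supset\tilde P$ be such that the simple roots in $\tilde L$ are those with $\alpha(H)\le C_1\kappa$. Write $x=ulk$ and $y=u'l'k'$, with $u\in U_Q$, $u'\in U_{Q^-}$, $l,l'\in L$ and $k,k'\in K$. All these elements have height $O(\kappa)$. We have
$$x^{-1}ay=k^{-1}\big[(ul)^{-1}(au'a^{-1})(ul)\big]\,l^{-1}al'\,\big[l'^{-1}(a^{-1}u^{-1}a)l'\big]\,k'.$$
Every root in $U_Q$ exceeds $C_1\kappa$ on $H$. So both brackets lie in $K$ if $C_1$ is large enough.

Write $a=a_1a_2$ with $a_1\in A_{\tilde L}$ and $\ell(a_2)\ll\kappa$. Apply the Cartan decomposition of $L$ to $l^{-1}a_2l'$. It shows that $h(x^{-1}ay)$ is $W$-conjugate to a point $Z$ within $O(\kappa)$ of $\mathfrak a_{\tilde L}$, with $Z_{\tilde L}=(H-Y_{\tilde P})_{\tilde L}$. The point $H-Y_{\tilde P}$ is also within $O(\kappa)$ of $\mathfrak a_{\tilde L}$. For small $\eta$, flatness gives the result. ∎

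Let $c_{\tilde P}=e^{\langle\Lambda,Y_{\tilde P}\rangle}$. Put $e_\omega=1$ if $\omega$ is trivial on $A_{\tilde M}$, and $e_\omega=0$ otherwise. For $N>a_{\tilde M}$ we claim that, uniformly in $x,y,R$,
$$\int_{A_{\tilde M}}\omega(a)\,\psi_R(x^{-1}ay)\,da=e_\omega\sum_{j<N}R^{a_{\tilde M}-j}\int\psi_j[c]+O\big(\kappa^NR^{a_{\tilde M}-N}\big).\tag{6}$$

Suppose $\kappa\le\eta R$. By Lemma 9 and Taylor's formula,
$$\psi_R(x^{-1}ay)=\sum_{j<N}R^{-j}\psi_j[c](H/R)+O\big((\kappa/R)^N\big),$$
and everything vanishes unless $|H|\ll R$. The function $\psi_j[c]$ has norm $O(\kappa^j)$ in a fixed finite-dimensional space of test functions. Poisson summation over the lattice $H_{\tilde M}(A_{\tilde M})$ gives (6).

Suppose $\kappa>\eta R$. The left side of (6) is $O(\kappa^{a_{\tilde M}})$, and the $j$-th term on the right is $O(\kappa^jR^{a_{\tilde M}-j})$. All these are absorbed by the error term. This proves (6).

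By Lemma 8, the coefficient of $R^{a_{\tilde G}}$ in (6) is $e_\omega(-1)^{a_{\tilde M}-a_{\tilde G}}v_{\tilde M}(x,y)$.

Now let $\gamma=x^{-1}\delta x$ be as in Lemma 3. Then
$$\int_G\omega(g)f_2(g^{-1}\gamma g)\psi_R(g)\,dg=\int_{A_{\tilde M}\backslash G}\omega(x^{-1}y)f_2(y^{-1}\delta y)\int_{A_{\tilde M}}\omega(a)\psi_R(x^{-1}ay)\,da\,dy .$$
Choose the representatives $y$ by Lemma 3 and insert (6). We obtain an asymptotic expansion whose coefficient of $R^{a_{\tilde G}}$ is $\Theta_{f_2}(\gamma)$. In particular $\Theta_{f_2}$ is measurable and independent of the choices. By approximation, the same holds for Schwartz $f_2$.

By Corollary 6, the coefficients and the error terms are integrable against $f_1$. We have proved:

**Proposition 10.** *$\mathcal I(R)$ has an asymptotic expansion in which the coefficient of $R^{a_{\tilde G}}$ is $J_{\rm geom}(f_1,f_2)$.*

## 6. The spectral expansion

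### 6.1 Input from the Plancherel theorem

Let $\sigma$ be a discrete series of $M\supset M_0$. Let $\mathcal X$ be the compact torus dual to the lattice $\mathfrak a_{M,F}=H_M(M)$, with Haar probability measure $d\lambda$. Realize $I_P(\lambda)=I_P(\sigma_\lambda)$ on a space $V_P$ of functions on $K$ independent of $\lambda$. Let $\Sigma_P$ be the set of reduced roots of $A_M$ in $P$. Inner products are antilinear in the first variable.

We use three results of Harish-Chandra.

**(H1)** [WP, Ch. IV and §V.2]. The operators $J_{P'|P}(\lambda)$ are rational in $\lambda$, multiplicative along minimal galleries, and compatible with induction. On $\mathcal X$ they satisfy $J_{P'|P}^*=J_{P|P'}$. If $P,P'$ are adjacent along $\alpha$, then $J_{P|P'}J_{P'|P}=\mu_\alpha^{-1}$, where $\mu_\alpha=\mu_{-\alpha}$ is a nonzero rational function, regular and nonnegative on $\mathcal X$. In this case $J_{P'|P}$ and $\mu_\alpha$ factor through a circle, the quotient of $\mathcal X$ by the wall of $\alpha$.

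**(H2)** [WP, §§III.4, IV.2, VIII.1]. The representation $I_P(\lambda)$ is irreducible for almost all $\lambda$. Two such irreducible representations are isomorphic exactly when their inducing data are conjugate. The Plancherel measure is carried by them. In the local coordinate $\lambda$ it is $c_\sigma\prod_{\alpha\in\Sigma_P}\mu_\alpha\,d\lambda$, for a constant $c_\sigma>0$. Only finitely many orbits $\{\sigma_\lambda\}$ give representations with nonzero $K_j$-fixed vectors.

**(H3)** [WP, §V.1, Lemmes VI.2.2 and VI.2.3], restated in [W, 1.12]. Let $u,v\in V_P$. Uniformly in $\lambda\in\mathcal X$, we have $|(u,I_P(\lambda,g)v)|\ll\Xi(g)$.

Further, let $Q=LU_Q$ be standard and $\eta>0$. Let $m\in M_0^+$ satisfy $\alpha(h(m))\ge\eta|h(m)|$ for the simple roots $\alpha$ outside $L$. Then, uniformly in $\lambda$,
$$\delta_Q(m)^{1/2}(u,I_P(\lambda,m)v)=c_Q\sum_s\big(J_{Q_s|sP}\,su,\ I^L_{sP\cap L}(s\sigma_\lambda,m)\,J_{Q'_s|sP}\,sv\big)+O\big(\Xi^L(m)e^{-c|h(m)|}\big).$$
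Here $c_Q,c>0$ are constants, and $s$ runs over the classes in $W/W^M$ with $sM\subset L$ and $sP\cap L$ standard. We have put $Q_s=(sP\cap L)U_Q$ and $Q_s'=(sP\cap L)U_{Q^-}$. The vectors $J\,su$ and $J\,sv$ are restricted to $K\cap L$.

We also use the standard bound $\delta_Q^{-1/2}\Xi^L\ll\Xi\,\ell^C$ on $M_0^+$.

By (H1) and the Fejér–Riesz theorem, there are rational functions $r_\alpha$ on the circle of $\alpha$ with $|r_\alpha|^{-2}=\mu_\alpha$ and $r_{-\alpha}=\overline{r_\alpha}$. Put
$$r_{P'|P}=\prod_{\alpha\in\Sigma_P\setminus\Sigma_{P'}}r_\alpha,\qquad J^\circ_{P'|P}=r_{P'|P}^{-1}J_{P'|P}.$$
The $J^\circ_{P'|P}$ are unitary and multiplicative. A rational function that is bounded on a circle is smooth there. Hence $J^\circ_{P'|P}$, $r_\alpha^{-1}$ and $r_{-\alpha}/r_\alpha$ are smooth on $\mathcal X$.

### 6.2 Wave packets are almost eigenfunctions of the cutoff

For $u\in V_P$, $v\in V_{P^-}$ and $H\in\mathfrak a_{M,F}$, put
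$$\phi_H(g)=\int_{\mathcal X}e^{-\langle\lambda,H\rangle}\big(u,\ I_P(\lambda,g)\,J_{P^-|P}(\lambda)^{-1}v\big)\,d\lambda .$$

**Lemma 11.** *For every $N$, uniformly in $g$, $H$ and $R$:*

1. *If $|H|\ge2|h(g)|$, then $|\phi_H(g)|\ll\Xi(g)(1+|H|)^{-N}$.*
2. *If $\mathrm{dist}(H,\mathfrak a_P^+)\le R^{1/2}$, then $\big|(\psi_R(g)-\psi(H/R))\,\phi_H(g)\big|\ll\Xi(g)\,(R+\ell(g))^{-N}$.*

*Proof.* The vectors $u,v$ have finitely many translates under $K$. So we may take $g=m\in M_0^+$. Put $Z=h(m)$.

We begin with a general estimate. Let $L$ be a standard Levi subgroup, and let $\mathcal Z$ be the convex hull of $W^LZ$. For $k\in K\cap L$, the Iwasawa projections of $km$ in $L$ lie in $\mathcal Z$. For a minimal parabolic subgroup this is [BT, 4.4.4]. The general case follows by averaging over the Weyl group of its Levi subgroup.

So a coefficient at $m$ of a family of representations of $L$ induced from discrete series is a trigonometric polynomial in $\lambda$, with frequencies in $\mathcal Z$. By (H3), its Fourier coefficients are $O(\Xi^L(m))$. For smooth $\beta$ we conclude that
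$$\int\beta(\lambda)e^{-\langle\lambda,H\rangle}\big(u',I^L(\lambda,m)v'\big)\,d\lambda\ll_N\Xi^L(m)\,\big(1+\mathrm{dist}(H,\mathcal Z)\big)^{-N}.\tag{7}$$
The case $L=G$ proves part 1.

For part 2, put $R'=\max(R,|Z|)$, which we may assume large. Fix a small $\eta>0$. Let $Q=LU_Q$ be standard, with the simple roots in $L$ being those with $\alpha(Z)\le\eta R'$. Then $|Z^L|\ll\eta R'$, and every root in $U_Q$ exceeds $\eta R'$ on $\mathcal Z$.

Apply (H3), with the smooth vector $J_{P^-|P}(\lambda)^{-1}v$ in place of $v$. If $Q=G$ there is no error term. Otherwise $|Z|\gg R'$, and the error term is negligible.

Consider the term indexed by $s$, and transport the $r_\alpha$ by $s$. If we replace each $J$ in this term by $J^\circ$, the scalar that comes out is
$$\frac{\overline{r_{Q_s|sP}}\;r_{Q'_s|sP}}{r_{sP^-|sP}}=\prod_{\alpha\in\Sigma_{sP}\text{ in }U_{Q^-}}\frac{r_{-\alpha}}{r_\alpha}\ \prod_{\alpha\in\Sigma_{sP}\text{ in }L}r_\alpha^{-1}.$$
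It is smooth. By (7), the contribution of $s$ to $\phi_H(m)$ is negligible unless $\mathrm{dist}(sH,\mathcal Z)\le R'^{1/2}$. Assume this inequality.

The roots in $U_Q$ are then at least $\eta R'/2$ on $sH$. The roots of $sP^-$ are at most $O(R^{1/2})$ on $sH$, by the hypothesis on $H$. Hence $sP\subset Q$. It follows that $Q_s=sP$ and that
$$J_{Q'_s|sP}\,J_{sP^-|sP}^{-1}=J_{sP^-|Q'_s}^{-1}.$$
The last operator is induced from $L$, so it is unchanged when $s\lambda$ is translated by $\xi\in i\mathfrak a_L^*$. Under this translation the whole integrand is multiplied by $e^{\langle\xi,Z-sH\rangle}$. So the contribution of $s$ vanishes unless $(sH)_L=Z_L$.

In that case, $sH$ and $Z$ both lie within $O(\eta R')$ of their common projection $Z_L$. Let $\psi$ be supported in the ball of radius $C_0\ge1$, and take $\eta$ small enough. If $R'\le2C_0R$, flatness gives $\psi(Z/R)=\psi(sH/R)=\psi(H/R)$. If $R'>2C_0R$, these values are all zero. In both cases the factor $\psi_R(m)-\psi(H/R)$ vanishes. ∎

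### 6.3 The truncated integral as a trace

Choose $K'=K_j$ such that $f_1,f_2$ are bi-$K'$-invariant and $\omega$ is trivial on $K'$. On $\mathcal H=L^2(K'\backslash G/K')$ consider the bounded operator
$$\mathcal K\phi(g)=\iint\overline{f_1(\gamma_1)}\,f_2(\gamma_2)\,(\omega\phi)(\gamma_1^{-1}g\gamma_2)\,d\gamma_1\,d\gamma_2 .$$
Here $\gamma_1^{-1}g\gamma_2$ is the element $g'\in G$ with $\gamma_1g'=g\gamma_2$. The kernel of $\mathcal K$ is $\omega(g')\int\overline{f_1(\gamma)}f_2(g^{-1}\gamma g')\,d\gamma$. Multiplication by $\psi_R$ has finite rank on $\mathcal H$. Therefore
$$\mathcal I(R)=\mathrm{Tr}(\mathcal K\psi_R).$$

For each $M$, choose $S\in\mathcal P(M)$ and one $\sigma$ in each orbit. Put $\mathcal E=\mathrm{End}(V_S^{K'})$, with the Hilbert–Schmidt norm, and $\rho=c_\sigma^{1/2}r_{S^-|S}^{-1}$. Then $|\rho|^2d\lambda$ is the Plancherel measure. For $\beta\in L^2(\mathcal X,\mathcal E)$ put
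$$\mathcal W\beta(g)=\int_{\mathcal X}\rho(\lambda)\,\mathrm{tr}\big(I_S(\lambda,g)\beta(\lambda)\big)\,d\lambda .$$

Write $\hat\phi(\pi)=\int\phi(g)\pi(g)^{-1}dg$, and extend this to $L^2$ by the Plancherel theorem. By (H2), $\mathcal W$ is a bounded map into $\mathcal H$, and almost everywhere
$$\mathcal W^*\phi(\lambda)=\bar\rho(\lambda)\,\hat\phi(I_S(\lambda)),\qquad\widehat{\mathcal W\beta}(\pi)=\sum_{\lambda:\,I_S(\lambda)\simeq\pi}\bar\rho(\lambda)^{-1}\beta(\lambda).\tag{8}$$
Counting the parameters of a generic $\pi$ gives
$$\sum_{M,\sigma}n_\sigma\,\mathcal W\mathcal W^*=1,\qquad n_\sigma=\frac{|W^M|}{|W|\,|\mathrm{Stab}_{\mathcal X}(\sigma)|}.$$

Let $b$ run over an orthonormal basis of $\mathcal E$, and put $b_H(\lambda)=e^{-\langle\lambda,H\rangle}b$ for $H\in\mathfrak a_{M,F}$. These functions form an orthonormal basis of $L^2(\mathcal X,\mathcal E)$. So
$$\mathcal I(R)=\sum_{M,\sigma}n_\sigma\sum_{H,b}\big(\mathcal Wb_H,\ \mathcal K\,\psi_R\,\mathcal Wb_H\big).\tag{9}$$

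**The action of $\psi_R$.** For $P\in\mathcal P(M)$, define a unitary map $\mathcal E\to\mathrm{Hom}(V_P^{K'},V_{P^-}^{K'})$, smooth in $\lambda$, by
$$\mathcal S_P(\lambda)b=\frac{r_{P^-|P}}{r_{S^-|S}}\;J^\circ_{P^-|S}\;b\;(J^\circ_{P|S})^{-1}.$$
These play the role of the scattering operators of [SV]. By construction,
$$\mathcal W\beta(g)=c_\sigma^{1/2}\int\mathrm{tr}\big(I_P(\lambda,g)\,J_{P^-|P}(\lambda)^{-1}\,\mathcal S_P(\lambda)\beta(\lambda)\big)\,d\lambda .\tag{10}$$
If $P$ and $P'$ are adjacent, $\mathcal S_{P'}\mathcal S_P^{-1}$ is constant along their wall. Hence
$$c^\lambda_P(\Lambda)=\mathcal S_P(\lambda)^{-1}\mathcal S_P(\lambda+\Lambda)$$
is a $(G,M)$-family with values in $\mathrm{End}\,\mathcal E$.

**Lemma 12.** *For every $N$, in the norm of $\mathcal H$ and uniformly in $H$,*
$$\psi_R\,\mathcal Wb_H=\sum_{j<N}R^{-j}\,\mathcal W\big(\lambda\mapsto\psi_j[c^\lambda](H/R)\,b_H(\lambda)\big)+O(R^{-N}).$$
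*For $|H|>2C_0R$, the sum is zero and the left side is $O(|H|^{-N})$.*

*Proof.* Choose $P$ with $H\in\overline{\mathfrak a_P^+}$. Expand $\mathcal S_P(\lambda)=\sum_Ye^{\langle\lambda,Y\rangle}s_Y$, where the $s_Y$ decrease rapidly. By (10), $\mathcal Wb_H$ is a sum over $Y$ of packets of the type $\phi_{H-Y}$. The packet indexed by $Y$ has norm $O(\|s_Y\|)$.

The terms with $|Y|>R^{1/2}$ contribute $O(R^{-\infty})$. On the others, Lemma 11(2) shows that $\psi_R$ acts as the scalar $\psi((H-Y)/R)$, up to $O(R^{-\infty})$. Now
$$\psi\big((H-Y)/R\big)=\sum_{j<N}\frac{R^{-j}}{j!}(-\partial_Y)^j\psi(H/R)+O\big(|Y|^NR^{-N}\big).$$
On the closed chamber of $P$ we have
$$\sum_Ye^{\langle\lambda,Y\rangle}s_Y\,\frac{(-\partial_Y)^j\psi}{j!}=\mathcal S_P(\lambda)\,\psi_j[c^\lambda].$$
Sum over $Y$ and use (10) again. The last assertion follows from Lemma 11(1), with $P=S$. ∎

**The action of $\mathcal K$.** Consider the pairs $(w,\nu)\in\tilde W(M)\times\mathcal X$ with $\sigma\circ\mathrm{ad}_w\simeq\omega\sigma_\nu$. There are finitely many. For each, put $\lambda'=w^{-1}\lambda+\nu$, so that $\sigma_\lambda\circ\mathrm{ad}_w\simeq\omega\sigma_{\lambda'}$. By (H2), for almost all $\lambda$ these $\lambda'$ are distinct, and they are all the solutions of $I_S(\lambda)\circ\theta\simeq\omega I_S(\lambda')$.

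Let $\tilde\Pi_\lambda$ be the map (1) for the pair $(\sigma_\lambda,\sigma_{\lambda'})$. We can choose it smooth in $\lambda$. Substituting (1) in the definition of $\mathcal K$ gives
$$\widehat{\mathcal K\phi}(I_S(\lambda))=\tilde\Pi_\lambda(f_2)\;\hat\phi(I_S(\lambda'))\;\tilde\Pi_\lambda(f_1)^* .$$
The same computation applies to $\omega^{-1}(I_S(\lambda)\circ\theta)$ when no pair $(w,\nu)$ exists; in that case $\mathcal W^*\mathcal K\mathcal W=0$. In all cases, (8) gives
$$\mathcal W^*\mathcal K\mathcal W\beta(\lambda)=\sum_{w,\nu}\mathcal A_{w,\nu}(\lambda)\beta(\lambda'),\qquad\mathcal A_{w,\nu}(\lambda)b=\frac{\bar\rho(\lambda)}{\bar\rho(\lambda')}\,\tilde\Pi_\lambda(f_2)\,b\,\tilde\Pi_\lambda(f_1)^*.\tag{11}$$

By transport of structure, $\mu_\alpha(\lambda')$ is a constant multiple of $\mu_{w\alpha}(\lambda)$. So $\rho(\lambda)/\rho(\lambda')$ is a product of rational functions of constant modulus on circles. Hence $\mathcal A_{w,\nu}$ is smooth.

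Suppose $\lambda'=\lambda$. As $\xi\to0$, the function $r_\alpha(\lambda+\xi)$ is asymptotic to a constant times $(\xi,\alpha)^{-n_\alpha}$. Also $n_{w\alpha}=n_\alpha$. So the value of $\bar\rho(\lambda)/\bar\rho(\lambda')$ at this point is
$$\prod_{\alpha\in\Sigma_S}\Big(\frac{(\xi,\alpha)}{(\xi,w\alpha)}\Big)^{n_\alpha}=\epsilon_{\sigma_\lambda}(w).\tag{12}$$

Combining (9), Lemma 12 and (11), we obtain
$$\mathcal I(R)=\sum_{M,\sigma}n_\sigma\sum_{w,\nu}\sum_{j<N}R^{-j}\sum_H\int_{\mathcal X}e^{\langle\lambda-\lambda',H\rangle}\,\mathrm{tr}_{\mathcal E}\Big(\mathcal A_{w,\nu}(\lambda)\,\psi_j[c^{\lambda'}](H/R)\Big)\,d\lambda+O\big(R^{\dim\mathfrak a_0-N}\big).\tag{13}$$

### 6.4 Localization at the fixed points

Fix $(w,\nu)$ and put $\tilde L=\tilde L_w$. The set $\mathcal X^{w,\nu}=\{\lambda:\lambda'=\lambda\}$ is a finite union of orbits of $i\mathfrak a_{\tilde L}^*$. Give it locally the measure of that space.

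**Lemma 13.** *Let $\beta\in C^\infty(\mathcal X)$, and let $\varphi\in C_c^\infty(\mathfrak a_M)$ be flat along $\mathfrak a_{\tilde L}$. Then*
$$\sum_H\varphi(H/R)\int_{\mathcal X}\beta(\lambda)e^{\langle\lambda-\lambda',H\rangle}d\lambda=\frac{R^{a_{\tilde L}}}{|\det(1-w\mid\mathfrak a_M/\mathfrak a_{\tilde L})|}\int_{\mathfrak a_{\tilde L}}\varphi\int_{\mathcal X^{w,\nu}}\beta+O(R^{-\infty}).$$

*Proof.* By Poisson summation, $\sum_H\varphi(H/R)e^{\langle\xi,H\rangle}$ is $O(R^{-\infty})$ for $\xi$ outside a neighbourhood of $0$ in $\mathcal X$. For $\xi$ near $0$, it equals the integral over $\mathfrak a_M$ divided by the covolume of $\mathfrak a_{M,F}$, up to $O(R^{-\infty})$. Dividing $d\lambda$ by this covolume gives the dual measure on $i\mathfrak a_M^*$.

We may thus assume that $\beta$ is supported near $\mathcal X^{w,\nu}$, and replace the sum by an integral. Write $\lambda=\lambda_0+\zeta$, with $\lambda_0\in\mathcal X^{w,\nu}$ and $\zeta$ small and orthogonal to $i\mathfrak a_{\tilde L}^*$. Then $\lambda-\lambda'=(1-w^{-1})\zeta$.

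The integral over $\zeta$ decreases rapidly in $H^{\tilde L}$. By flatness we may therefore replace $\varphi(H/R)$ by $\varphi(H_{\tilde L}/R)$. Fourier inversion in $(\zeta,H^{\tilde L})$ gives the formula. ∎

By (F), the trace in (13) is a finite sum of products $\beta(\lambda)\varphi(H/R)$ as in Lemma 13. So the term indexed by $(w,\nu,j)$ is a constant times $R^{a_{\tilde L}-j}$, up to $O(R^{-\infty})$. The power $R^{a_{\tilde G}}$ occurs for $j=a_{\tilde L}-a_{\tilde G}$. By (F) and Lemma 8, its coefficient is
$$|\det(1-w\mid\mathfrak a_M/\mathfrak a_{\tilde L})|^{-1}\int_{\mathcal X^{w,\nu}}\mathrm{tr}_{\mathcal E}\big(\mathcal A_{w,\nu}(\lambda)\,c^\lambda_{\tilde L}\big)\,d\lambda .\tag{14}$$

The integrand is smooth. It remains to identify it.

Replacing $S$ by another $S_1$ multiplies all the $\mathcal S_P$ on the right by one operator, which is a scalar times conjugation by $J^\circ_{S|S_1}$. This conjugates $c^\lambda_{\tilde L}$. At a fixed point it conjugates $\mathcal A_{w,\nu}(\lambda)$ in the same way. Indeed, the two versions of $\tilde\Pi_\lambda$ correspond up to a scalar of modulus one, by irreducibility for generic $\lambda\in\mathcal X$ and by continuity in general. So we may assume $S\subset P_1$ with $\tilde P_1\in\mathcal P(\tilde L)$.

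Let $\Lambda\in i\mathfrak a_{\tilde L}^*$ and $\tilde Q\in\mathcal P(\tilde L)$. Write $\mathcal J_Q^\circ$ for $\mathcal J_Q$ formed with the operators $J^\circ$, and put $r_Q=\prod_{\alpha\text{ in }U_Q}r_\alpha$. The operators and scalars attached to roots in $L$ do not depend on $\Lambda$. Hence, for generic $\lambda\in\mathcal X^{w,\nu}$,
$$c^\lambda_{Q(S)}(\Lambda)\,b=\frac{r_Q(\lambda+\Lambda)}{r_Q(\lambda)}\cdot\frac{r_{P_1}(\lambda)}{r_{P_1}(\lambda+\Lambda)}\;\mathcal J^\circ_{Q^-}(\Lambda)\;b\;\mathcal J^\circ_Q(\Lambda)^* .$$
The second fraction does not depend on $\tilde Q$, so it may be dropped. Since $r_Q=r_{Q^-(S)|S}\,\overline{r_{Q(S)|S}}$, the first fraction turns both operators $\mathcal J^\circ$ into $\mathcal J$.

The trace of $b\mapsto XbY^*$ on $\mathcal E$ is $\mathrm{tr}X\cdot\overline{\mathrm{tr}Y}$. Using (11) and (12), we obtain $\epsilon_{\sigma_\lambda}(w)$ times the family (2), with $Q$ and $Q^-$ exchanged. Therefore
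$$\mathrm{tr}_{\mathcal E}\big(\mathcal A_{w,\nu}(\lambda)\,c^\lambda_{\tilde L}\big)=(-1)^{a_{\tilde L}-a_{\tilde G}}\,\epsilon_{\sigma_\lambda}(w)\,J_{\sigma_\lambda,w}(f_1,f_2).\tag{15}$$

The disjoint union of the $\mathcal X^{w,\nu}$ over $\nu$ covers the part of $\Pi_2(M)^w$ in the orbit of $\sigma$, with degree $|\mathrm{Stab}_{\mathcal X}(\sigma)|$. Summing (14) with the weights $n_\sigma$ therefore shows that the coefficient of $R^{a_{\tilde G}}$ in $\mathcal I(R)$ is $J_{\rm spec}(f_1,f_2)$.

**Proof of Theorem A.** For compactly supported functions, compare this with Proposition 10. Such functions are dense among the bi-$K'$-invariant Schwartz functions. On that space $J_{\rm geom}$ is continuous, by Corollary 6. So is $J_{\rm spec}$: by (15) it is a finite sum of integrals over compact sets, and by (H3) we have $\|\tilde\Pi_\lambda(f)\|\ll\int|f|\,\Xi$ uniformly in $\lambda$. ∎

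## 7. Local integrability of characters

We first prove Theorem B when $(\pi,V)$ is irreducible and tempered. As in the programme of [AGKS3], we approximate the character by truncated averages of matrix coefficients. Our approximation comes from the building, and Proposition 5 makes it converge in $L^1_{\rm loc}$.

### 7.1 The approximation

Let $U_x$ be the Schneider–Stuhler compact open subgroups of a fixed level, indexed by the facets $x$ of the reduced building. They satisfy $U_{gx}=gU_xg^{-1}$. Let $o$ be the vertex fixed by $K$, and take the level so large that $V_0=V^{U_o}\ne0$. Let $e_x$ be the projection onto $V^{U_x}$. We use the following theorem of Meyer and Solleveld, valid over any non-archimedean local field.

> [MS, Theorem 2.12]. If $\Sigma$ is a finite convex subcomplex, then $u_\Sigma=\sum_{x\in\Sigma}(-1)^{\dim x}e_x$ is an idempotent. Its image is the sum of the spaces $V^{U_x}$ over the vertices $x$ of $\Sigma$.

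For large $n$, the group $K_n$ fixes a chamber pointwise, so it preserves types. Its fixed point set $\Sigma_n$ is then a $K$-stable convex subcomplex. It has two further properties.

- It contains $go$ if $n\ge C\ell(g)$, because then $g^{-1}K_ng\subset K$.
- Each of its facets is $gx_i$, with $x_i$ in a fixed finite set and $\ell(g)\ll n$.

For the second property, write the facet as $kmx_i$ with $m\in M_0^+$. Then $m^{-1}K_nm$ fixes $x_i$. The stabilizer of $x_i$ meets each root group $U_{-\alpha}$ in a bounded set. The group $K_n\cap U_{-\alpha}$ has an element at distance at least $e^{-Cn}$ from $1$. So $\alpha(h(m))\ll n$ for all simple $\alpha$, and we may adjust $m$ by $A_G$.

Put $u_n=u_{\Sigma_n}$ and $\Theta_n(\gamma)=\mathrm{tr}(u_n\tilde\pi(\gamma))$. The images of the $u_n$ increase to $V$. Hence for $f\in C_c^\infty(\tilde G)$,
$$\int f\,\Theta_n=\mathrm{tr}\,\tilde\pi(f)\quad\text{for all large }n.\tag{16}$$

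The facet $gx_i$ contributes to $\Theta_n(\gamma)$ a term of absolute value $|\mathrm{tr}(e_{x_i}\tilde\pi(g^{-1}\gamma g))|$. Since $\pi$ is tempered, this is $O(\Xi(g^{-1}\gamma g))$. Therefore
$$|\Theta_n(\gamma)|\ll\int_{\ell(g)\le Cn}\Xi(g^{-1}\gamma g)\,dg\ll n^d\,\Phi(\gamma).\tag{17}$$

### 7.2 Effective stabilization

Fix a compact open set $\Omega\subset\tilde G$. Following Harish-Chandra [HC2], put
$$\mathcal T_\gamma=\int_K\pi(k)\tilde\pi(\gamma)\pi(k)^{-1}\,dk .$$
The next lemma is a quantitative form of his submersion principle. For related effective statements, see [AGKS2].

**Lemma 14.** *For regular $\gamma\in\Omega$, we have $\mathcal T_\gamma V\subset V^{K_j}$ for some $j\ll\ell^*(\gamma)$.*

*Proof.* The space $V$ is spanned by the $\pi(km)V_0$, with $k\in K$ and $m\in M_0^+$. All the spaces $\pi(m)V_0$ are fixed by one compact open subgroup $K_P'$ of $P_0$. The operator $\mathcal T_\gamma$ commutes with $K$, and $K$ normalizes $K_j$. So it is enough to treat a vector $v$ fixed by $K_P'$. For such $v$,
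$$\mathcal T_\gamma v=\int_K\int_{K'_P}\omega(kp^{-1})\,\tilde\pi(k\gamma k^{-1}p)v\,dp\,dk .\tag{18}$$

Up to translations, the differential of $(k,p)\mapsto k\gamma k^{-1}p$ is
$$(X,Y)\mapsto\big(\mathrm{Ad}(k\gamma k^{-1})^{-1}-1\big)X+Y,\qquad X\in\mathfrak g,\ Y\in\mathfrak p_0 .$$
By Lemma 2(2) it is surjective at every regular $\bar F$-point. By the Nullstellensatz in $F[\tilde G][1/D]$, one of its maximal minors has valuation $O(\ell^*(\gamma))$.

Cover $\Omega\times K\times K_P'$ by finitely many charts in which the map is given by power series with integral coefficients, and in which $\omega$ and the Haar densities are constant. In these charts, some minor at each point has valuation at most $i$, with $i\ll\ell^*(\gamma)$.

Cut the source into balls of radius $|\varpi|^{i+1}$. On each ball, fix the coordinates not involved in such a minor. By Hensel's lemma, the map in the remaining coordinates is a bijection onto a coset of a lattice containing $\varpi^{2i+1}\mathcal O^{\dim G}$, and its Jacobian has constant absolute value.

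So the image of the measure in (18) is left invariant under $K_j$ for some $j\ll\ell^*(\gamma)$. ∎

**Lemma 15.** *There is $C$ such that $V^{K_j}\subset u_nV$ whenever $j\ge1$ and $n\ge Cj$.*

*Proof.* Let $e_j$ be the projection onto $V^{K_j}$. This space is spanned by the vectors $\pi(k)e_j\pi(m)v$, with $k\in K$, $m\in M_0^+$ and $v\in V_0$.

Let $\alpha$ be a simple root, and $LU$ the maximal standard parabolic subgroup whose Levi subgroup omits $\alpha$. Choose $a\in A_L$ with $\alpha(H_0(a))>0$. The Jacquet module of $V$ for $U^-$ has finite length. So it is killed by $q(\pi(a))$ for some monic polynomial $q$, say of degree $t$. Hence $q(\pi(a))V_0$ is killed by averaging over a fixed compact subgroup $U_1\subset U^-$.

Suppose $\alpha(h(m))\ge C_1j$, with $C_1$ large. Then $m'=ma^{-t}$ lies in $M_0^+$, and $m'U_1m'^{-1}\subset K_j$. Thus
$$e_j\,\pi(m')\,q(\pi(a))\,v=0 .$$
This expresses $e_j\pi(m)v$ in terms of the vectors $e_j\pi(ma^{-i})v$ with $1\le i\le t$. For these, the value of $\alpha$ is smaller and the values of the other simple roots are unchanged.

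Repeat this reduction, and use that $A_G$ acts by scalars. We find that $V^{K_j}$ lies in the span of the spaces $\pi(g)V_0=V^{U_{go}}$ with $\ell(g)\ll j$. These vertices $go$ lie in $\Sigma_n$ when $n\ge Cj$. ∎

### 7.3 Proof of Theorem B

**Tempered case.** The operator $u_n$ commutes with $K$, so $\Theta_n(\gamma)=\mathrm{tr}(u_n\mathcal T_\gamma)$. By Lemmas 14 and 15, we have $u_n\mathcal T_\gamma=\mathcal T_\gamma$ for $\gamma\in\Omega$ and $n\ge C\ell^*(\gamma)$. So on $\Omega$, the difference $\Theta_{n+1}-\Theta_n$ is supported where $\ell^*(\gamma)>n/C$. By (17) and Proposition 5,
$$\int_\Omega|\Theta_{n+1}-\Theta_n|\ll n^{d}\cdot n^{-d-2}\int_\Omega\ell^*(\gamma)^{d+2}\,\Phi(\gamma)\,d\gamma\ll n^{-2}.$$
Thus $\Theta_n$ converges in $L^1(\Omega)$. By (16), its limit represents the character.

**Induced representations.** Let $\tilde P=\tilde MU$, and let $\tilde\tau$ be an $\omega$-representation of $\tilde M$ with locally integrable character $\Theta_{\tilde\tau}$. By the twisted van Dijk formula [L], the character of the induced representation is a constant times
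$$f\mapsto\int_K\int_{\tilde M}\int_U\omega(k)\,f(k^{-1}\delta uk)\,\delta_P(\delta)^{1/2}\,\Theta_{\tilde\tau}(\delta)\,du\,d\delta\,dk .$$
The map $(k,\delta,u)\mapsto k^{-1}\delta uk$ is proper. By Lemma 2(2), it is a submersion outside the null set $D(\delta)=0$. So this distribution is an absolutely continuous Radon measure, that is, a locally integrable function.

**General case.** By additivity we may assume that $\tilde\pi$ is simple. Then $\pi$ is semisimple. If $\pi$ has several isotypic components, $\tilde G$ permutes them without fixed points, and the character is zero. If it has only one, simplicity forces $\pi$ to be irreducible.

By the Langlands classification [BW, Ch. XI, §2], $\pi$ is the unique irreducible quotient of some $I_P(\tau_\nu)$, with $P$ standard, $\tau$ tempered and $\nu$ strictly positive. The triple $(P,\tau,\nu)$ is unique, and the other constituents have parameters of strictly smaller norm.

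Since $\pi\circ\theta\simeq\omega\pi$ and $\omega$ is unitary, uniqueness gives $\theta P=P$, $\theta\nu=\nu$ and $\tau\circ\theta\simeq\omega\tau$. So $\tau_\nu$ extends to an $\omega$-representation of $\tilde M$. Its character is a tempered character times a locally constant function, so it is locally integrable.

After rescaling this extension, the induced $\omega$-representation has $\tilde\pi$ as a quotient, and its character is locally integrable. There are finitely many irreducible representations with the cuspidal support of $\pi$. By induction on $|\nu|$ among them, the character of the kernel is locally integrable. Hence so is the character of $\tilde\pi$. ∎

## References

- [A1] J. Arthur, *A local trace formula*, Publ. Math. IHÉS 73 (1991).
- [A2] J. Arthur, *On the Fourier transforms of weighted orbital integrals*, J. reine angew. Math. 452 (1994).
- [AAGKS] A. Aizenbud, N. Avni, D. Gourevitch, D. Kazhdan, E. Sayag, *A proof of Harish-Chandra's integrability theorem for cuspidal representations of $\mathrm{GL}_n(\mathbb F_\ell((t)))$*, arXiv:2606.14279.
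- [AGKS1] A. Aizenbud, D. Gourevitch, D. Kazhdan, E. Sayag, I. Glazer, Y. Hendel, *On Harish-Chandra's integrability theorem in positive characteristic*, arXiv:2602.16389.
- [AGKS2] A. Aizenbud, D. Gourevitch, D. Kazhdan, E. Sayag, *Effective results in representation theory of reductive groups over local fields*, arXiv:2611.04659.
- [AGKS3] A. Aizenbud, D. Gourevitch, D. Kazhdan, E. Sayag, *Effective and explicit version of the Kazhdan–Yom-Din formula for characters of tempered representations*, arXiv:2611.22821.
- [Bi] L. Billera, *The algebra of continuous piecewise polynomials*, Adv. Math. 76 (1989).
- [BPW] R. Beuzart-Plessis, C. Wan, *A local twisted trace formula for Whittaker induction of coregular symmetric pairs: the geometric side*, arXiv:2312.10845.
- [BT] F. Bruhat, J. Tits, *Groupes réductifs sur un corps local I*, Publ. Math. IHÉS 41 (1972).
- [BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.
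- [C] L. Clozel, *Characters of non-connected, reductive $p$-adic groups*, Canad. J. Math. 39 (1987).
- [CGH] R. Cluckers, J. Gordon, I. Halupczok, *Local integrability results in harmonic analysis on reductive groups in large positive characteristic*, Ann. Sci. ÉNS 47 (2014).
- [HC1] Harish-Chandra, *Admissible invariant distributions on reductive $p$-adic groups*, AMS, 1999.
- [HC2] Harish-Chandra, *A submersion principle and its applications*, Proc. Indian Acad. Sci. 90 (1981).
- [L] B. Lemaire, *Caractères tordus des représentations admissibles*, arXiv:1007.3576.
- [LW] J.-P. Labesse, J.-L. Waldspurger, *La formule des traces tordue d'après le Friday Morning Seminar*, CRM Monograph Series 31, 2013.
- [MS] R. Meyer, M. Solleveld, *Resolutions for representations of reductive $p$-adic groups via their buildings*, J. reine angew. Math. 647 (2010); arXiv:0902.4856.
- [R] F. Rodier, *Intégrabilité locale des caractères du groupe $GL(n,k)$ où $k$ est un corps local de caractéristique positive*, Duke Math. J. 52 (1985).
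- [St] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. AMS 80 (1968).
- [SV] Y. Sakellaridis, A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).
- [T] C.-C. Tsai, *On local integrability results for $p$-adic reductive groups*, arXiv:2604.15079.
- [W] J.-L. Waldspurger, *La formule des traces locale tordue*, version of 13 September 2012; published in C. Mœglin, J.-L. Waldspurger, Mem. AMS 251 (2018).
- [WP] J.-L. Waldspurger, *La formule de Plancherel pour les groupes $p$-adiques, d'après Harish-Chandra*, J. Inst. Math. Jussieu 2 (2003).
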